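\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}

\title{A dichotomy for 4-coloring: excluding one induced subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of 4-coloring $H$-free graphs for every graph $H$. The problem is solvable in polynomial time if $H$ is an induced subgraph of $P_6+rP_2$, of $P_5+P_3+rP_1$, or of $rP_4$ for some $r$, and it is NP-complete otherwise. The same classification holds for precoloring extension. Our algorithm for $(P_6+rP_2)$-free graphs does not use the known algorithm for $P_6$-free graphs, and so it also gives a new and much shorter proof of that result.

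We also classify list 4-coloring. There the polynomial cases are the same, except that $P_6+rP_2$ has to be replaced by $P_5+rP_2$.
\end{abstract}

\section{Introduction}

A \emph{$k$-coloring} of a graph $G$ assigns to each vertex a color from $[k]=\{1,\dots,k\}$ so that adjacent vertices get different colors. The \emph{$k$-coloring problem} asks whether one exists. In \emph{$k$-precoloring extension} the colors of some vertices are prescribed. In \emph{list $k$-coloring} every vertex $v$ must take its color from a given list $L(v)\subseteq[k]$. Each of these problems generalizes the one before it.

A graph is \emph{$H$-free} if it has no induced subgraph isomorphic to $H$. We write $P_t$ for the path on $t$ vertices, $H+H'$ for a disjoint union, and $rH$ for the disjoint union of $r$ copies of $H$. We shall use the following three algorithms.

\begin{theorem}\label{thm:known}
The following problems are solvable in polynomial time.
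\begin{enumerate}[(a)]
\item 2-SAT, and hence list coloring with lists of size at most two \cite{APT}.
\item List $k$-coloring of $P_5$-free graphs, for every fixed $k$ \cite{HKLSS}.
\item List 3-coloring of $(P_6+rP_3)$-free graphs, for every fixed $r$ \cite{CHSZ}.
\end{enumerate}
\end{theorem}

A central question in this area is for which pairs $(k,H)$ one can $k$-color $H$-free graphs efficiently; see the survey \cite{GJPS}. For $k\ge3$ the problem is NP-complete if $H$ contains a cycle \cite{KL,KKTW} or an induced claw \cite{Hol,LG}. This leaves the disjoint unions of paths.

For $k=3$, Bonomo, Chudnovsky, Maceli, Schaudt, Stein and Zhong \cite{BCMSSZ} solved the case $H=P_7$, and the same authors with Goedgebeur \cite{BCGMSSZ} gave a faster algorithm for triangle-free inputs. Every union of paths admits a quasi-polynomial algorithm \cite{PPR}. For $k\ge5$, list $k$-coloring was classified by Hajebi, Li and Spirkl \cite{HLS} and by Chudnovsky, Hajebi and Spirkl \cite{CHS}. The polynomial cases are the induced subgraphs of $rP_3$ and of $P_5+rP_1$ (see \cite{CGKP} for the latter), and these cases are polynomial for every $k$. Recently, Rz\k{a}\.zewski \cite{Rz} proved the hardness result needed to obtain the same classification without lists for $k\ge6$.

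For $k=4$, Huang \cite{Huang} proved NP-completeness for $P_7$-free graphs. Chudnovsky, Spirkl and Zhong \cite{CSZ}, in two long papers, gave a polynomial algorithm for 4-precoloring extension in $P_6$-free graphs. List 4-coloring is NP-complete in that class, by a theorem of Golovach, Paulusma and Song \cite{GPS}. These results settle the case of connected $H$, but they leave infinitely many graphs, such as $P_4+P_2$, $P_5+P_2$ and $P_6+P_1$. Our main theorem settles all of them.

\begin{theorem}\label{thm:main}
Let $H$ be a graph. If $H$ is an induced subgraph of $P_6+rP_2$, of $P_5+P_3+rP_1$, or of $rP_4$ for some $r$, then 4-coloring and 4-precoloring extension are solvable in polynomial time for $H$-free graphs. Otherwise both problems are NP-complete.
\end{theorem}

\begin{theorem}\label{thm:mainlist}
List 4-coloring of $H$-free graphs is solvable in polynomial time if $H$ is an induced subgraph of $P_5+rP_2$, of $P_5+P_3+rP_1$, or of $rP_4$ for some $r$. Otherwise it is NP-complete.
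\end{theorem}

Both theorems follow from the next three, in which $r\ge1$ is fixed.

\begin{theorem}\label{thm:P6}
4-precoloring extension is solvable in polynomial time for $(P_6+rP_2)$-free graphs.
\end{theorem}

\begin{theorem}\label{thm:list}
List 4-coloring is solvable in polynomial time for $rP_4$-free graphs, for $(P_5+P_3+rP_1)$-free graphs, and for $(P_5+rP_2)$-free graphs.
\end{theorem}

\begin{theorem}\label{thm:hard}
4-coloring is NP-complete for $(P_5+P_4)$-free graphs, and also for graphs that are both $(P_6+P_3)$-free and $(P_5+P_3+P_2)$-free.
\end{theorem}

All our algorithms start from one lemma. After polynomially many guesses, every small configuration that survives has many copies in the graph, and two copies can only be joined at positions with disjoint lists. Its proof combines the minimax theorem with bounded VC-dimension, as Bousquet, Lagoutte and Thomass\'e \cite{BLT} did for clique--stable set separation. Hypergraph transversals were used for list coloring in \cite{HLS}.

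We borrow several other ideas. Growing a precolored seed until few vertices are mixed on edges, and finishing with 2-SAT, is the strategy of \cite{BCMSSZ,BCGMSSZ,CSZ}. Bounding a process by the length of an induced path goes back to Gy\'arf\'as \cite{Gy}. Taking the majority of three solutions is standard in constraint satisfaction \cite{JCC}. Our reductions, like the one in \cite{GPS}, make vertices with disjoint lists adjacent. The degrees of our polynomials are very large, and we do not try to reduce them.

Section~\ref{sec:defs} fixes notation, and Section~\ref{sec:copies} proves the lemma on copies. Theorem~\ref{thm:P6} is proved in Section~\ref{sec:P6} and Theorem~\ref{thm:list} in Section~\ref{sec:list}. Section~\ref{sec:hard} contains the two reductions and derives the classifications.

\section{Basic definitions}\label{sec:defs}

Graphs are finite and simple, and we often identify a vertex set with the subgraph it induces. Two disjoint sets are \emph{complete} (\emph{anticomplete}) to each other if all (none) of the possible edges between them are present. A vertex $v\notin A$ is \emph{mixed} on $A$ if it has both a neighbor and a non-neighbor in $A$. If $A$ is connected, then $v$ is also mixed on an edge of $A$. Two vertices are \emph{false twins} if they have the same neighborhood. Since $P_6$ and $P_6+rP_2$ have no false twins, adding false twins to a graph creates neither of them.

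We write $134$ for the list $\{1,3,4\}$, and $\bar S$ for $[4]\setminus S$. Two lists with at least two colors each are disjoint only if they are $S$ and $\bar S$ with $|S|=2$. We call such lists, and vertices carrying them, \emph{complementary}. A vertex is \emph{wide} if its list has at least three colors. An induced path is \emph{live} if the lists of its vertices pairwise intersect.

\emph{Bounded} means bounded by a function of $H$. To \emph{guess} a bounded number of vertices and sets of colors means to branch over the polynomially many possibilities. We always analyze the branch whose guesses agree with one fixed solution. Other branches do no harm: a branch is accepted only after we have checked the coloring it returns, or the structure on which its answer relies.

\section{Copies of small configurations}\label{sec:copies}

We need the sampling theorem of Vapnik and Chervonenkis \cite{VC}. For all $d$ and $\eta,\delta>0$ there is $M_0$ with the following property. For every set system of VC-dimension at most $d$, and every probability distribution on its ground set, a sample of $M\ge M_0$ independent points estimates the measures of all the sets to within $\eta$, with probability at least $1-\delta$.

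The neighborhoods in a 4-colorable $P_t$-free graph have bounded VC-dimension. Indeed, a large shattered set contains a large stable set $x_1,x_2,\dots$. For $i<j$ some vertex $v_{ij}$ has exactly the neighbors $x_i,x_j$ in this set. By Ramsey's theorem we may assume that all $v_{ij}$ have the same color, and then $x_1-v_{12}-x_2-v_{23}-\cdots$ is a long induced path.

\begin{lemma}\label{lem:cover}
Let $G$ be 4-colorable and $P_t$-free. Consider a family of \emph{objects} and a family of \emph{moves}, each described by a bounded tuple of vertices and a bounded amount of further data. Suppose that whether a move \emph{destroys} an object depends only on these data and on the adjacencies and equalities among the vertices. If for every distribution on the objects some move destroys a random object with probability at least a constant $\varepsilon>0$, then a bounded number of moves destroy all objects.
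\end{lemma}

\begin{proof}
For each object consider the set of moves that destroy it. By the Sauer--Shelah lemma \cite{Sauer} applied to neighborhoods, these sets have polynomially many traces on any $N$ moves. So they form a system of bounded VC-dimension. By the minimax theorem, some distribution on the moves gives each of these sets measure at least $\varepsilon$. A bounded sample meets all of them.
\end{proof}

In the next lemma every vertex $v$ has a list $\La(v)\subseteq[4]$. The unknown solution $\vp$ assigns to $v$ a non-empty \emph{set} $\vp(v)\subseteq\La(v)$, and adjacent vertices get disjoint sets. Initially all vertices are \emph{active}. To \emph{fix} a vertex whose set $\vp(v)$ is known means to make it inactive, without changing any list $\La$. To \emph{plant a seed} $s$ with color $c\in\vp(s)$ means to guess $\vp(s)$, to fix $s$, and to delete $c$ from the lists of its active neighbors.

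\begin{lemma}\label{lem:copies}
Let $t,k,m$ be constants. Let $G$ be $P_t$-free, and let each vertex carry a \emph{tag} from a bounded set. With a bounded number of guesses we can plant a bounded number of seeds and fix further vertices so that the following holds. Every set $F$ of at most $k$ active vertices has $M\ge m$ disjoint induced copies $F^1,\dots,F^M$ in $G$ with the properties below, where $x^i$ denotes the copy of $x\in F$ in $F^i$.
\begin{enumerate}[(a)]
\item The vertex $x^i$ has the same tag as $x$, and its initial list contains $\La(x)$.
\item If $i\ne j$ and $\La(x)\cap\La(y)\ne\emptyset$, then $x^i$ is not adjacent to $y^j$.
\item A vertex $w$ is adjacent to at most $M/20$ of the vertices $x^i$ if $\vp(w)\cap\La(x)\neq\emptyset$, and also if $w$ is active and $|\La(w)\cap\La(x)|\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $M\ge m$ large, put $\eta=1/(20k^2M^2)$, and choose $M'$ large in terms of $\eta$. The \emph{type} of an ordered set of at most $k$ active vertices records its adjacencies, tags and current lists. We treat the types one at a time, in order of non-increasing total list size. The objects are the sets that currently have the given type, and $\La(x)$ denotes the list at position $x$. There are two kinds of moves.

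The first kind plants a seed $s$ with a color $c\in\vp(s)$, where $s$ is any vertex of $G$. It destroys the objects that contain $s$, or contain a neighbor of $s$ with $c$ in its list.

The second kind is given by a position $x$ and a sequence of $M'$ vertices. Let $Z$ be the set of vertices adjacent to more than $2\eta M'$ terms of the sequence. The move is allowed only if $\vp(z)\cap\La(x)=\emptyset$ for all $z\in Z$. It fixes every active $z\in Z$ with $|\La(z)\setminus\La(x)|=1$, and destroys the objects containing such a vertex.

If boundedly many moves destroy all objects, we guess and perform them. Otherwise, by Lemma~\ref{lem:cover}, there is a distribution under which every move destroys a random object with probability less than $\eta$. Then each vertex lies in a random object with probability less than $\eta$. Also, a vertex $w$ with $\vp(w)\cap\La(x)\ne\emptyset$ is adjacent to position $x$ with probability less than $\eta$.

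Let $x,y$ be positions, possibly equal, whose lists intersect. As there are only four colors, we may assume that $|\La(y)\setminus\La(x)|\le1$. Take $M'$ samples of position $x$ that estimate all neighborhoods to within $\eta$. They define an allowed move of the second kind, and this move destroys every object whose position $y$ lies in $Z$. A vertex outside $Z$ is adjacent to position $x$ with probability at most $3\eta$. So for two independent objects, position $x$ of one is adjacent to position $y$ of the other with probability at most $4\eta$.

Hence $M$ independent objects are disjoint and satisfy (b) with probability at least $3/4$. By the sampling theorem we may also require the first half of (c). We guess such objects and plant all their vertices as seeds. If $|\La(x)|\ge3$, we fix every active $w$ adjacent to more than $M/20$ of the $x^i$; we know that $\vp(w)$ consists of the color outside $\La(x)$. If $|\La(x)|=2$, no vertex whose list still contains $\La(x)$ is adjacent to any $x^i$. This gives the second half of (c).

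Finally, let $F$ be active at the end. Its type can only change to a type treated later. So at some moment its own type was treated and copies were chosen. Properties (a)--(c) remain true when lists shrink.
\end{proof}

We always take $m$ sufficiently large. When we do not need (c), Ramsey's theorem lets us assume that for $i\ne j$ the adjacency of $x^i$ and $y^j$ depends only on $x$, $y$ and whether $i<j$. If there are such edges, we call $x,y$ a \emph{dense pair}. By (b), the two lists of a dense pair are disjoint.

\section{A 4-coloring algorithm for $(P_6+rP_2)$-free graphs}\label{sec:P6}

In this section we prove Theorem~\ref{thm:P6}. Let $G$ be $(P_6+rP_2)$-free, and let $\vp_0$ be a 4-coloring extending the given precoloring. In particular, $G$ has no $K_5$ and no long induced path. The precolored vertices are fixed, but they are not seeds. We treat the components of the remaining graph separately, so we may assume that the active graph is connected. All lists $\La(v)$ start as $[4]$, and only seeds change them. For $S\subseteq[4]$ let $Z_S$ be the set of active vertices $v$ with $S\subseteq\La(v)$.

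\subsection{Bags and seeds}

Every active vertex $v$ represents a connected set $B(v)\ni v$ of vertices of $G$, its \emph{bag}. Initially $B(v)=\{v\}$. The bags are disjoint, and two bags are complete or anticomplete to each other. We put $\vp(v)=\vp_0(B(v))$, and fixing $v$ fixes its whole bag.

The \emph{true list} of a vertex in $B(v)$ consists of the colors that $\vp_0$ does not use on its fixed neighbors. It is known to the algorithm and contained in $\La(v)$. The word \emph{list} alone refers to $\La$. A set of colors is \emph{sufficient} for $v$ if $B(v)$ can be colored from the true lists with these colors. The \emph{clauses} of $v$ are the minimal sets that meet all sufficient sets. So a set is sufficient exactly if it meets every clause. Our task is to give the active vertices sufficient sets, disjoint on adjacent vertices.

\begin{claim}\label{cl:light}
Suppose that Lemma~\ref{lem:copies} has just been applied to the active graph with $k\ge2$, that $|S|\ge2$, and that $Z_S$ contains an edge. Let $W_S$ consist of $Z_S$, the active vertices $v$ with $\vp(v)\cap S\ne\emptyset$, and the seeds with a color in $S$. Then $W_S$ is $P_6$-free.
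\end{claim}

\begin{proof}
The $M$ copies of an edge of $Z_S$ are pairwise anticomplete. Each vertex of $W_S$ has neighbors in at most $M/10$ of them. This follows from (c), or from (a) for seeds planted before the lemma was applied. So an induced $P_6$ in $W_S$ would be disjoint from and anticomplete to $r$ of the copies.
\end{proof}

\begin{claim}\label{cl:heads}
Let $q$ be a vertex. Consider a family of induced paths $q-v-a-b$, all inside one $P_6$-free set, whose \emph{heads} $v$ are pairwise non-adjacent. Then there is a bounded set of heads that contains, for each of the paths, a neighbor of $a$ or of $b$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:cover} it suffices to show that among any five of the paths, the head of one is adjacent to the vertex $a$ or $b$ of another. Suppose not. As $G$ has no $K_5$, we may assume that $a_1$ and $a_2$ are non-adjacent. If $b_1$ is adjacent to $a_2$, then $v_3-q-v_2-a_2-b_1-a_1$ is an induced $P_6$. Otherwise $b_1-a_1-v_1-q-v_2-a_2$ is one.
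\end{proof}

\subsection{Edges whose ends share three colors}

\begin{claim}\label{cl:modules}
Let $|S|\ge3$ and suppose that $W_S$ is $P_6$-free. By planting a bounded number of seeds we can ensure that every active vertex $v\notin Z_S$ that is mixed on an edge of $Z_S$ has $\vp(v)\cap S=\emptyset$.
\end{claim}

\begin{proof}
The \emph{parent} of an active vertex $v\notin Z_S$ is the first seed with a color in $S$ that is adjacent to $v$. We go through the seeds $q$ with a color in $S$ in the order of planting, including the new ones. For each $c\in S$, consider the induced paths $q-v-a-b$ in which $q$ is the parent of $v$, $c\in\vp(v)$, and $a,b\in Z_S$. Plant the heads given by Claim~\ref{cl:heads} with color $c$. Then $a$ or $b$ leaves $Z_S$ in each of these paths, and no such path for $q$ can appear later.

Each seed causes boundedly many new ones. If each of $q_0,q_1,\dots$ causes the next, then $q_{j-1}$ is the parent of $q_j$, so $q_j$ is non-adjacent to $q_0,\dots,q_{j-2}$. This sequence is an induced path, and so its length is bounded.
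\end{proof}

To \emph{contract} a component $D$ of $Z_S$ on which no active vertex is mixed, we keep one vertex of $D$ with a largest list and give it the union of the bags. We can decide whether a set of at most three colors is sufficient for the new bag. Namely, we replace every vertex of $D$ by false twins, one for each of its clauses and with that clause as its list, and apply Theorem~\ref{thm:known}(c).

\medskip\noindent\textbf{Step 1.} If the active graph contains an induced $P_6$, we plant its vertices, together with the ends of a maximal induced matching anticomplete to it. This matching has fewer than $r$ edges, and now $Z_{[4]}$ is stable. Otherwise we plant one seed and apply Claim~\ref{cl:modules} with $S=[4]$. Then every component of $Z_{[4]}$ has an active neighbor, which is complete to it, and we contract the component. Such a bag uses at most three colors, so we declare $[4]$ sufficient for it only if a smaller set is. In both cases $Z_{[4]}$ is now stable.

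\medskip\noindent\textbf{Step 2.} For each of the four sets $S$ of size three we apply Lemma~\ref{lem:copies}, and then, if $Z_S$ has an edge, Claims~\ref{cl:light} and~\ref{cl:modules}. We fix the active vertices outside $Z_S$ that are mixed on an edge of $Z_S$; they have the color outside $S$. Then we contract the components of $Z_S$. Here we can also test the set $[4]$. The color outside $S$ occurs only in lists of the stable set $Z_{[4]}$, so it may be given to all those vertices, and three colors remain.

\medskip
From now on the bags do not change, and \emph{adjacent active vertices share at most two colors in their lists}.

\subsection{Paths on three vertices}

\noindent\textbf{Step 3.} We apply Lemma~\ref{lem:copies} twice, with $k=10$. In the first application the tag of $v$ is the union of the true lists in $B(v)$. Let $\La_0$ denote the lists after this application. For $|S|=2$, let $W_S$ be the set defined at that moment as in Claim~\ref{cl:light}. In the second application the tag of $v$ is its set of neighbors among the seeds planted so far. For an edge $uv$ put $\lambda(uv)=\La_0(u)\cap\La_0(v)$.

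\begin{claim}\label{cl:oldlabel}
If $v-a-b$ is a live induced path at the end of Step 3, then $\lambda(va)=\lambda(ab)$.
\end{claim}

\begin{proof}
Otherwise, by symmetry, some color $c\in\lambda(ab)$ is missing from $\La_0(v)$. So a seed $q$ of color $c$ is adjacent to $v$ and not to $a$ or $b$. The copies of the path from the second application are pairwise anticomplete, and $q$ is adjacent to each of them in the same way. Two copies form an induced $P_7$ with $q$. It is anticomplete to the other copies of $ab$, a contradiction.
\end{proof}

Call a live induced path $v-a-b$ \emph{bad} if some color $c\in\La(a)\cap\La(b)$ is missing from $\La(v)$. Its \emph{head} is $v$. By Claim~\ref{cl:oldlabel}, $\lambda(va)=\lambda(ab)=\{c,c'\}$, where $c'$ is the color that $\La(v)$ shares with $\La(a)$. We call $\{c,c'\}$ the \emph{pair} of the path. Its \emph{parent} is the first seed of color $c$ adjacent to $v$. This seed was planted after the first application in Step 3.

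\medskip\noindent\textbf{Step 4.} We go through the seeds $q$ in the order of planting, including the new ones. For all colors $c',e$, consider the bad paths with parent $q$ and pair $S=\{c,c'\}$ for which $c'\in\vp(v)$ and $e\in\La(v)\cap\La(b)$. Together with $q$ they lie in $W_S$. We plant the heads given by Claim~\ref{cl:heads} with color $c'$.

\begin{claim}\label{cl:step4}
Step 4 plants a bounded number of seeds. Afterwards every bad path with head $v$ and pair $S$ satisfies $\vp(v)\cap S=\emptyset$.
\end{claim}

\begin{proof}
If $e\ne c'$, then no chosen head is adjacent to $b$, since the two would share the three colors $c,c',e$ in $\La_0$. So in each path of a family, either $a$ loses $c'$, or $e=c'$ and $b$ loses $e$. A path that is bad at the end and has $c'\in\vp(v)$ would have belonged to one of these families and suffered neither loss. This proves the second statement.

Let $s$ be planted with color $c'$ as the head of a bad path $s-a'-b'$ with pair $\{c,c'\}$. Suppose that $s$ is the parent of a bad path $v-a-b$ with pair $\{c',d\}$. We show that $d=c$. At the end of Step 3 the lists of $s,a',v,a,b$ all contained $c'$, so Claim~\ref{cl:oldlabel} applies to every induced $P_3$ on these vertices. Thus $d$ lies in $\La_0$ of every vertex of the induced path $s-v-a-b$. If $d\ne c$, then $d\notin\La_0(a')$, so $a'$ is not mixed on any edge of that path. Hence $a'$ is adjacent to $a$ and $b$. Now the paths $s-a'-a$ and $s-a'-b$ show that $c\in\lambda(ab)$. So $\lambda(ab)$ has three colors, a contradiction.

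Consequently, if each of $q_0,q_1,\dots$ causes the next, their colors alternate between two values. Seeds of the same color are non-adjacent, and $q_{j-1}$ is the first seed of its color adjacent to $q_j$. So the sequence is an induced path, and its length is bounded.
\end{proof}

\noindent\textbf{Step 5.} We fix, as long as possible, the vertices $v$ of the following two kinds. In both cases $\vp(v)$ is known.
\begin{itemize}
\item Claim~\ref{cl:step4}, applied to the bad paths with head $v$, leaves only one color for $v$.
\item $|\La(v)|\le2$, and $B(v)$ is not a single vertex with two colors in its true list.
\end{itemize}

Let $v-a-b$ be a remaining bad path, with pair $S$. Then $\La(v)$ consists of $\bar S$ and one color of $S$, and $\La_0(v)=[4]$. Hence $v$ has no wide neighbor, and $\La(a)=S$. We \emph{mark $v$ for $S$}, and forbid the colors of $S$ on $B(v)$. No vertex is marked for two pairs. We have reached the following property.
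\begin{equation}\tag{$*$}
\parbox{0.85\textwidth}{If $v-a-b$ is a live induced path and $\La(a)\cap\La(b)\not\subseteq\La(v)$, then $v$ is marked for $\La(a)$. Marked vertices are wide and have no wide neighbors.}
\end{equation}

\subsection{The structure of the remaining graph}

The \emph{label} of an edge $uv$ is $\La(u)\cap\La(v)$. Two vertices are \emph{inert} if their lists are disjoint or one is marked for the list of the other. They are \emph{linked} if they are adjacent or inert. Linked vertices never share a color. We color isolated vertices at once.

\begin{claim}\label{cl:K4}
Let $t$ be an unmarked wide vertex all of whose edges have labels of size one. If $t$ has a clause of size at least three, then $t$ can be deleted.
\end{claim}

\begin{proof}
We may assume that $\La(t)=134$. This list is a clause, so each of its colors alone is sufficient. The neighbors of $t$ fall into three parts, with lists $12$, $23$ and $24$. By $(*)$ the parts are complete to each other, and every neighbor of a part with color $2$ in its list is itself adjacent to $t$.

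Suppose that a coloring of the other vertices leaves no color for $t$. Then all three parts are non-empty, and they are stable because there is no $K_5$. At most one part uses color $2$. Recolor that part, or any part if there is none, entirely with $2$. This frees a color for $t$.
\end{proof}

We delete such vertices as long as possible. For $|S|=2$, an \emph{$S$-class} is a component $C$ of $Z_S$ that has an edge. All its edges have label $S$, and it is $P_6$-free by Claim~\ref{cl:light}. By $(*)$, an outside neighbor of $C$ with a color of $S$ in its list is either marked for $S$ or complete to $C$. We call $C$ \emph{free} if all such neighbors are marked for $S$.

We call $C$ \emph{closed} if the following holds. Every outside vertex adjacent to a wide vertex of $C$ is adjacent to all wide vertices of $C$ and linked to the other vertices of $C$. All other edges leaving $C$ have inert ends.

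\begin{claim}\label{cl:closed}
Let $C$ be an $S$-class with a wide vertex. If $C$ is not free, or if it has two adjacent wide vertices $t_1,t_2$ with no common neighbor in $C$, then $C$ is closed.
\end{claim}

\begin{proof}
By the remarks above, we need only consider a vertex $x$ with list $\bar S$ that is adjacent to a wide vertex $t\in C$. We must show that $x$ is adjacent to every wide $t'\in C$.

If $C$ is not free, some vertex $z$ with exactly one color of $S$ in its list is complete to $C$. Applying $(*)$ to $x-t-z$ shows that $x$ is adjacent to $z$. Applying it to $x-z-t'$ shows that $x$ is adjacent to $t'$.

In the second case, suppose that $x$ is not complete to $C$. Since $C$ is $P_6$-free, it has a connected subset $F$ with at most nine vertices that contains $t_1,t_2$ and on which $x$ is mixed. Take the copies of $F\cup\{x\}$ from the second application in Step 3. Every dense pair consists of $x$ and a vertex with list $S$. Let $D$ be the set of these partners of $x$.

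If $D=\emptyset$, put $v=x$ and choose an edge $ab$ of $F$ on which $x$ is mixed. As $x$ has a wide neighbor, $\La_0(x)$ misses a color of $S$. Let $h$ be a seed responsible for this.

If $D\ne\emptyset$, the component of $F\setminus D$ containing $t_1t_2$ has a neighbor $v\in D$. Since $v$ is not adjacent to both $t_1$ and $t_2$, it is mixed on an edge $ab$ of that component. Let $h$ be a copy of $x$ adjacent to many copies of $v$.

In both cases, $h$ and two copies of $\{v,a,b\}$ form an induced $P_7$ that is anticomplete to $r$ further copies of $ab$, a contradiction.
\end{proof}

Consider the graph formed by the edges with labels of size two. A \emph{cluster} is a component of it that has an edge and contains an unmarked wide vertex. A cluster is a union of classes. These classes meet only in wide vertices, and each of them contains a wide vertex.

\begin{claim}\label{cl:clusters}
In every cluster, either all classes are closed, or all classes are free and any two adjacent wide vertices of a class have a common neighbor in that class.
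\end{claim}

\begin{proof}
Let an $S$-class $C$ and a different $S'$-class $C'$ meet in $t$. If $S$ and $S'$ intersect, then a neighbor of $t$ in $C$ is unmarked and has exactly one color of $S'$. So $C'$ is not free, and by symmetry neither is $C$. If $S'=\bar S$, then $\La(t)=[4]$ and the neighbors of $t$ have lists of size two. So a vertex showing that $C$ is not free shows the same for $C'$. Hence, if one class of the cluster is not free, then none is, and Claim~\ref{cl:closed} applies.

Now let all classes be free, and let $C$ contain adjacent wide vertices $t_1,t_2$ with no common neighbor in $C$. Then $C$ is closed. Suppose that $C$ meets another class $C'$ in $t$. Then $S'=\bar S$, and a neighbor of $t$ in $C'$ is adjacent to $t_1$. But $t_1$ is unmarked and has exactly one color of $\bar S$, so $C'$ is not free. Thus the cluster equals $C$.
\end{proof}

We call a cluster \emph{closed} in the first case and \emph{open} otherwise.

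\begin{claim}\label{cl:blob}
Let $K$ be a closed cluster, and let $N$ be the set of outside vertices adjacent to a wide vertex of $K$. Then $N$ meets no cluster. In polynomial time we can find a 2-SAT formula on the colors of $N$ which says that a coloring of the vertices outside $K$ extends to $K$.
\end{claim}

\begin{proof}
Passing from class to class through wide vertices, we see that $N$ is complete to the wide vertices of $K$ and linked to all of $K$. All other edges leaving $K$ have inert ends. So exactly the colors not used on $N$ are available for $K$.

Let $t\in K$ be wide and unmarked. Its edges to $N$ have labels of size one. So every vertex of $N$ has a list of size two containing the color missing from $\La(t)$. By $(*)$, vertices of $N$ with different lists are adjacent. If $x\in N$ were in a cluster, then $t$ would be complete to the class of $x$. The edge from $t$ to a wide vertex of that class has a label of size two, which would put $x$ into $K$.

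If all of $N$ has one list, the condition depends only on which of its two colors are used on $N$. Otherwise, as $K$ needs two colors, $N$ must have exactly two lists and each of its two parts must be monochromatic. In both cases we have a condition on two Boolean values, which is expressible in 2-SAT.

It remains to decide whether $K$ can be colored from a given set of colors. Choose an $S$-class $C\subseteq K$. For every other class $C'\subseteq K$, some vertex of $C\setminus C'$ is adjacent to all wide vertices of $C'$. If $C'$ meets $C$ in a vertex, take a neighbor of that vertex in $C$. Otherwise use induction along a sequence of intersecting classes, and the fact that $C'$ is closed.

Now guess the set $A$ of colors used on $C$, where $|A|\ge2$. Colors outside $S$ cause no conflicts inside $C$, so coloring $C$ from $A$ is a 2-SAT problem. A vertex of $K\setminus C$ with a non-inert edge to $C$ is linked to all of $C$ and must avoid $A$. Every wide vertex of $K\setminus C$ has a neighbor in $C$, so it is marked or complete to $C$. Thus at most two colors remain for each vertex of $K\setminus C$, and we have another 2-SAT problem.
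\end{proof}

Let $C$ be an $S$-class of an open cluster. A marked vertex of $C$ is marked for $\bar S$, since otherwise the middle vertex of its bad path would show that $C$ is not free. If a wide $t\in C$ has a neighbor with list $S$, we discard the colorings of $B(t)$ that use both colors of $S$, and recompute its clauses.

For each wide $t\in C$ and each clause $Q$ of $t$ that meets $S$, we call $(t,Q\cap S)$ a \emph{request}. Given a set of requests, replace each wide vertex of $C$ by false twins, one for each of its requests in the set, with list $Q\cap S$. The set is \emph{feasible} if the resulting graph can be colored.

\begin{claim}\label{cl:requests}
A minimal infeasible set has at most two requests.
\end{claim}

\begin{proof}
Let $S=34$, and suppose that there are at least three requests. Two adjacent requests have a common neighbor with list $S$, so they are already infeasible. Hence the requests are pairwise non-adjacent.

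The uncolorable graph is $P_6$-free. So it contains an induced $C_3$ or $C_5$, or an uncolorable induced path on at most five vertices in which exactly the ends have lists of size one. By minimality this subgraph contains all the requests. It must therefore be a path $t_1-u-t_2-u'-t_3$, where $u,u'$ have list $34$ and the requests are $(t_1,4)$, $(t_2,34)$ and $(t_3,3)$.

Some $w_1\in B(t_1)$ lacks $3$ in its true list. Otherwise, since $B(t_1)$ never uses both $3$ and $4$, we could always replace $4$ by $3$ there, and every clause containing $4$ would contain $3$. So $w_1$ has a fixed neighbor $x$ with $\vp_0(x)=3$. For $i=2,3$ a clause of $t_i$ contains $3$, so some $w_i\in B(t_i)$ has $3$ in its true list. Then $x-w_1-u-w_2-u'-w_3$ is an induced $P_6$.

Take the copies of the edge $ut_2$ from the first application in Step 3. By the choice of tags, their bags contain $M$ pairwise anticomplete edges whose ends had $3$ in their true lists when that application began. If $x$ was fixed before then, it has no neighbor on these edges. Otherwise Lemma~\ref{lem:copies}(c) applies to its bag. The same statement applies to the bags of the other five vertices of the path. So the $P_6$ is disjoint from and anticomplete to $r$ of the edges, a contradiction.
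\end{proof}

\subsection{The algorithm and its complexity}

We build a 2-SAT formula with a variable for each request. It also has a variable $y_{v,c}$, meaning that $v$ may use $c$, for every active $v$ outside the closed clusters and every $c\in\La(v)$. We omit $y_{v,c}$ if $c\in S$ and $v$ lies in an $S$-class of an open cluster. Since such a class is free, the colors of $S$ cause no conflicts between it and the rest of the graph.

The formula forbids the infeasible sets of at most two requests, which we find by Theorem~\ref{thm:known}(a). It forbids adjacent vertices to share a color and marked vertices to use forbidden colors. It includes the formulas from Claim~\ref{cl:blob}. Finally it requires every clause of every vertex outside the closed clusters to be met; vertices with list $S$ in an $S$-class of an open cluster are already covered by feasibility.

Each of these last conditions has at most two literals. This is clear for vertices that are marked or not wide. For an unmarked wide vertex in no cluster it follows from Claim~\ref{cl:K4}. Let $t$ be a wide vertex of an $S$-class in an open cluster. The part of a clause inside $S$ is one request. The part inside $\bar S$ is a single color, or a request of an $\bar S$-class, or consists of colors that occur in no label at $t$ and can be used freely.

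By Claims~\ref{cl:blob} and~\ref{cl:requests}, the formula is satisfiable exactly if the remaining vertices can be colored. From a solution we color the bags and reinsert the vertices deleted in Claim~\ref{cl:K4}. Steps 1--4 make a bounded number of guesses in total, and everything else takes polynomial time in each branch. This proves Theorem~\ref{thm:P6}.

\section{List 4-coloring}\label{sec:list}

We now prove Theorem~\ref{thm:list}. Apply Lemma~\ref{lem:copies} to the given lists, with $k=50$ and with each $\vp(v)$ a single color. Delete the colors of fixed vertices from the lists of their neighbors, fix the vertices with one color left, and repeat. We obtain an instance $(G,L)$ whose lists have at least two colors. Every set of at most $50$ of its vertices has many copies in the input graph that satisfy Lemma~\ref{lem:copies}(b).

\subsection{List 4-coloring of $rP_4$-free graphs}

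The copies of a live $P_4$ would be pairwise anticomplete, so $(G,L)$ has no live induced $P_4$. Call $E\subseteq V(G)$ \emph{admissible} if no wide vertex of $E$ has a neighbor outside $E$.

\begin{lemma}\label{lem:helly}
Let $(G,L)$ have lists of size at least two and no live induced $P_4$, and let $E$ be admissible. A coloring of some vertices outside $E$ extends to $E$ if all its restrictions to at most two vertices do.
\end{lemma}

\begin{proof}
Call the colored vertices \emph{pins}. By induction on their number, it suffices to prove the following. If $\vp_1,\vp_2,\vp_3$ are colorings of $E$ and every pin is respected by at least two of them, then some coloring of $E$ respects all pins.

Delete the edges between complementary vertices, and let $T$ be the set of wide vertices. We prove the statement more generally, allowing arbitrary lists on $T\cap E$. In this proof only vertices outside $T$ are called complementary, and \emph{linked} means adjacent or complementary. Our assumption is that every induced $P_4$ contains two complementary vertices. Take a counterexample with $|E|$ minimum, where each set of false twins in $T\cap E$ is counted once. It has two properties.
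\begin{enumerate}[(R1)]
\item No two vertices $y,y'\in E\setminus T$ have the same list and satisfy $N(y)\subseteq N(y')$. Otherwise we could delete $y$.
\item No connected set $D\subseteq E$ with $|D|\ge2$ contains a vertex $t\in T$ such that $N(D)\subseteq N(t)$ and $N(D)$ is linked to all of $D$. Otherwise we could replace $D$ by false twins in $T$ with neighborhood $N(D)$, whose lists are the minimal sets meeting every set of colors that suffices for $D$.
\end{enumerate}

Join two vertices of $T\cap E$ if they are adjacent or false twins, and call the resulting components \emph{groups}. A neighbor of a group $K$ is \emph{shared} if it has a neighbor in another group, and \emph{private} otherwise. Let $K^+$ consist of $K$ and its private neighbors. Each of the following facts holds because otherwise there would be an induced $P_4$ without complementary vertices.
\begin{enumerate}[(i)]
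\item A vertex of $N(K)$ with a neighbor outside $K\cup N(K)$ is complete to $K$.
\item A shared neighbor of $K$ is linked to all of $K^+$.
\item If $w\notin K\cup N(K)$ is adjacent to a private neighbor of $K$, then $w$ has no neighbor in a group.
\item Let $y,y'$ be neighbors of $t\in T$ that are not linked. A neighbor $z\ne t$ of $y$ is adjacent to $t$ or linked to $y'$.
\item If two shared neighbors of $K$ are not complementary, then their sets of adjacent groups are nested. If they are also non-adjacent, these sets are equal.
\end{enumerate}
From (R1), (iv) and (v) we get one more fact.
\begin{enumerate}[(i)]
\setcounter{enumi}{5}
\item Let $y,y'$ be distinct non-adjacent shared neighbors of $K$ with the same list. Then $y$ has a neighbor $z$ that is not adjacent to $y'$. This $z$ is a shared neighbor of $K$, adjacent to every group adjacent to $y$.
\end{enumerate}

For $w\in E\setminus T$ let $\mu(w)$ be the color that $w$ has in at least two of the $\vp_i$. For a pin let $\mu(w)$ be its color, and write $\vp_i(w)=\mu(w)$ if $\vp_i$ respects it. Then $\mu$ is proper. A coloring of $K^+$ has an \emph{outer conflict} $(u,w)$ if it gives $u$ the color $\mu(w)$ of a neighbor $w\notin K\cup N(K)$. It has an \emph{inner conflict} at a shared neighbor $y$ of $K$ if it uses the color $\mu(y)$. If every $K^+$ had a coloring without conflicts, then by (iii) these colorings and $\mu$ would together respect all pins. So fix $K$ such that every coloring of $K^+$, and in particular each $\vp_i$, has a conflict.

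For an outer conflict $(u_i,w_i)$ of $\vp_i$, write $L(u_i)=\{\alpha_i,\beta_i\}$ with $\beta_i=\mu(w_i)$. For $j\neq i$ we have $\vp_j(w_i)=\beta_i$ and $\vp_j(u_i)=\alpha_i$. For an inner conflict $y_i$ of $\vp_i$, write $\gamma_i=\mu(y_i)$. Then $\vp_j(y_i)=\gamma_i$ for $j\ne i$. Note also:
\begin{enumerate}[(i)]
\setcounter{enumi}{6}
\item Every shared neighbor $y$ of $K$ with $\beta_i\in L(y)$ is adjacent to $w_i$.
\end{enumerate}
Otherwise $w_i-u_i-y-t'$ is a forbidden $P_4$, where $t'$ is a neighbor of $y$ in another group.

\medskip\noindent\emph{Case 1: $\vp_1$ and $\vp_2$ have outer conflicts.} Let $t\in K$. If $\beta_1=\beta_2$, then $w_1-u_1-u_2-w_2$ or $w_1-u_1-t-u_2$ is a forbidden $P_4$. If $\alpha_2=\beta_1$, then $\vp_1$ and $\vp_3$ show that $u_2$ is adjacent to neither $u_1$ nor $w_1$, contrary to (iv). So $\beta_1\notin\{\alpha_2,\beta_2\}$, and the same holds for any outer conflicts of two different colorings.

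The color of a conflict of $\vp_3$ differs from $\alpha_1,\alpha_2,\beta_1,\beta_2$. We have just seen this for an outer conflict, and for an inner one it follows from (ii). Hence $\alpha_1=\alpha_2=:\alpha$, and the conflict of $\vp_3$ has the fourth color $\gamma$. If that conflict is outer, then likewise $\alpha_3=\alpha$. It follows that every outer conflict $(u,w)$ of $\vp_1$ has $L(u)=\{\alpha,\beta_1\}$ and $\mu(w)=\beta_1$. An inner conflict of $\vp_1$ would also have color $\beta_1$, by (ii). This contradicts (vii), as $\mu$ is proper.

Let $B$ be the set of vertices $u$ in conflicts of $\vp_1$. Let $Y$ be the set of their neighbors in $K^+$ that have color $\alpha$ in $\vp_1$. We claim that $\vp_2(y)=\beta_1$ for every $y\in Y$. Both $\vp_2$ and $\vp_3$ give $B$ the color $\alpha$, so neither gives it to $y$. Since $\vp_1(u_2)=\alpha$, the vertex $y$ is not adjacent to $u_2$, and so $y\notin K$. If $\vp_2(y)=\beta_2$, then $y$ is adjacent to $w_2$ by (iv), which forces $\vp_3(y)=\alpha$. If $\vp_2(y)=\gamma$, then $y$ has the same color in $\vp_2$ as $y_3$ or $w_3$. But it is linked to that vertex, by (ii) or (iv). The claim follows.

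Now change $\vp_1$ by giving $B$ the color $\alpha$ and $Y$ the color $\beta_1$. Let $y\in Y$ be adjacent to $u\in B$, and let $(u,w)$ be a conflict. A neighbor $z\in K^+$ of $y$ with $\vp_1(z)=\beta_1$ lies in $B$, since otherwise $z-y-u-w$ is a forbidden $P_4$. So the new coloring of $K^+$ is proper. It has no conflict at $B$, where it agrees with $\vp_2$ and $\vp_3$. It has no inner conflict of color $\beta_1$, because $\vp_1$ has none. An outer conflict at $Y$ would be one of $\vp_2$ with color $\beta_1$, which is impossible. So there is no conflict, a contradiction.

\medskip\noindent\emph{Case 2: only $\vp_1$ has an outer conflict.} By (ii), the colors $\alpha_1,\beta_1,\gamma_2,\gamma_3$ are distinct. By (ii) and (vii), $\vp_2$ gives all shared neighbors of $K$ the color $\gamma_3$, and $\vp_3$ gives them all the color $\gamma_2$. So they form a stable set and have the same list. This contradicts (vi) for $y_2$ and $y_3$.

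\medskip\noindent\emph{Case 3: all conflicts are inner.} By (ii), $\gamma_1,\gamma_2,\gamma_3$ are distinct. We first find a group $K'\ne K$ such that $\mu$ uses three colors on $A=N(K)\cap N(K')$. If no two of $y_1,y_2,y_3$ are complementary, we use (v). So let $y_1,y_2$ be complementary, and say $L(y_1)=\{\gamma_1,\gamma_3\}$. Then $\vp_1(y_1)=\vp_1(y_3)$, so $y_1,y_3$ are non-adjacent and see the same groups. If $L(y_3)\ne L(y_1)$, we apply (v) to $y_2,y_3$. Otherwise let $z$ be the neighbor of $y_1$ given by (vi). Neither $\vp_1$ nor $\vp_3$ gives $z$ a color of $L(y_1)$. So $\mu(z)\notin L(y_1)$, and we use $y_1,y_3,z$.

Take $t\in K$ and $t'\in K'$, so that $A=N(t)\cap N(t')$. Every neighbor of $t$ or $t'$ outside $A$ is linked to all of $A$, as in (ii). Since $t,t'$ are not false twins, we may assume, exchanging the two groups if necessary, that $t$ has such a neighbor. Let $D$ be the component containing $t$ of the set of vertices of $E\setminus A$ that are linked to all of $A$. As $D$ has an edge, each $\vp_i$ uses at most two colors on $A$. Each color that $\mu$ uses on $A$ appears there in two of the $\vp_i$. So we may rename the colors so that $\vp_i(A)=\{1,2,3\}\setminus\{i\}$. Then $A$ splits by lists into stable sets $A_{12},A_{13},A_{23}$.

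By (R2), some $v\in D$ has a neighbor $v'\notin D\cup A$. Suppose that $v'$ is linked to all of $A$. Then it is a pin, and its color is $4$. But $v\notin T$ and $\vp_i(v)\in\{i,4\}$ for all $i$, so two of the colorings give $v$ the color $4$. This is impossible. Hence $v'$ is not linked to some $y\in A$, say $y\in A_{12}$, and $v'$ is adjacent to neither $t$ nor $t'$.

One of $t,t'$ is not adjacent to $v$, so $v'$ is linked to every vertex of $A$ that is adjacent to $v$. Therefore $v$ is complementary to $y$, and $v'$ is linked to $A_{13}\cup A_{23}$. By symmetry we may assume that $v'$ is complete to $A_{13}$. By (iv), $v'$ is anticomplete to $A_{12}$, and consequently $A_{13}$ is complete to $A_{12}$.

If $A_{13}\neq\emptyset$, then $\vp_1$ and $\vp_3$ color $A_{12}$ with $2$, while $\vp_1$ and $\vp_2$ color $A_{13}$ with $3$. So $\mu$ does not use $1$ on $A$, a contradiction. Thus $A_{13}=\emptyset$. Some $y'\in A$ has $\mu(y')=2$, and by symmetry $y'\in A_{12}$. Then $\vp_3(y')=2$, so $y'$ has no neighbor in $A$. But $A_{12}$ also has a vertex with $\mu=1$, and this contradicts (vi).
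\end{proof}

The \emph{table} of a set $E$ records which colorings of at most two vertices outside $E$ extend to $E$. If $E$ is admissible, Lemma~\ref{lem:helly} lets us compute the table of $E\cup\{v\}$ from that of $E$, by trying every color for $v$. Starting with $E=\emptyset$, we add all vertices that are not wide, one at a time. Then we add the components $K$ of the set of wide vertices, one at a time. All these sets are admissible.

If $|K|>1$, then $K$ is connected and $P_4$-free, so it splits into two non-empty parts that are complete to each other \cite{Sei}. For each way of dividing the four colors between the parts, we restrict the lists in $K$ accordingly. We discard the division if a list becomes empty, and we enlarge lists of size one to size two within the old list. Every coloring obeys one of these list systems, and none of them has a live $P_4$. For each system we add the vertices of $K$ that are no longer wide, and treat the components of the remaining ones recursively. The table of $E\cup K$ is the union of the resulting tables.

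After one division the wide vertices of each remaining component have the same list of size three. After a second division none is left. So the recursion has depth two, and the algorithm is polynomial.

\subsection{List 4-coloring of $(P_5+P_3+rP_1)$-free and $(P_5+rP_2)$-free graphs}

If a color of $L(v)$ is in the list of no neighbor of $v$, we color $v$ with it and delete $v$. We may assume that no such color remains and that $G$ is connected. By Theorem~\ref{thm:known} we may also assume that $G$ has a wide vertex $t$ and an induced $P_5$, say $P$.

\begin{claim}\label{cl:pair}
There are complementary lists, carried by vertex sets $X$ and $U$, such that $G-X-U$ is $P_3$-free and both $G-X$ and $G-U$ are $P_5$-free.
\end{claim}

\begin{proof}
Suppose not. For each of the three pairs $\Pi$ of complementary lists, choose an \emph{obstruction}: an induced $P_3$ avoiding both lists, or an induced $P_5$ avoiding one of them. Let $F$ consist of
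\begin{itemize}
\item the obstructions and, for each of their vertices, a neighbor with an intersecting list;
\item the path $P$, and an induced $P_3$ through $t$;
\item for every color of $L(t)$, a neighbor of $t$ with that color in its list.
\end{itemize}
Take the copies of $F$. Call a vertex \emph{dense} if it belongs to a dense pair; $t$ is not dense. Suppose that $a,h$ is a dense pair, $s$ is a neighbor of $a$, and $s,h$ is not a dense pair. Then two copies of $sa$ and one copy of $h$ form an induced $P_5$, which we denote by $P(s,a)$.

Let $H=P_5+P_3+rP_1$. Further copies of $t$ supply the isolated vertices, so no few copies of $F$ contain an induced $P_5+P_3$. Thus the chosen $P_3$ through $t$ has a dense vertex, and hence an edge $sa$ with $a$ dense and $s$ not dense. Let $\Pi$ be the pair containing $L(a)$. All neighbors of $P(s,a)$ in other copies have lists in $\Pi$. So the vertices of $F$ with lists outside $\Pi$ contain no induced $P_3$. They contain no dense pair either, since its copies contain an induced $P_3$. The obstruction for $\Pi$ is therefore a $P_5$ with no dense pair. Two of its copies contain $P_5+P_3$, a contradiction.

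Let $H=P_5+rP_2$. For each neighbor $a\in F$ of $t$, the copies of $ta$ are pairwise anticomplete, so $P$ shows that $a$ is dense. Fix one such $a$, and let $\Pi$ be the pair containing $L(a)$. The path $P(t,a)$ shows that every edge of $F$ that is not a dense pair has an end with its list in $\Pi$. In particular, the chosen neighbors of $t$ have lists in $\Pi$, and both lists occur among them.

Let $w$ be a vertex of the obstruction for $\Pi$ with $L(w)\notin\Pi$. Its chosen neighbor $s$ has $L(s)\in\Pi$. If $w$ were dense, then $P(s,w)$ would be anticomplete to the other copies of $ta'$, where $a'$ is a chosen neighbor of $t$ with list $L(s)$. So $w$ is not dense, and the obstruction contains no dense pair. If it is a $P_5$, its copies contain $H$. If it is a $P_3$, its edges have no end with its list in $\Pi$. Both are contradictions.
\end{proof}

Say that $X$ has list $12$ and $U$ has list $34$. The rest of $G$ is a union of pairwise anticomplete cliques $K_1,\dots,K_p$, and we may assume that each has at most four vertices. We must choose sets $J_i\subseteq K_i$ such that $U\cup\bigcup J_i$ can be colored with $3,4$ and $X\cup\bigcup(K_i\setminus J_i)$ with $1,2$.

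\begin{claim}\label{cl:side}
For each $i$ let $\mathcal Q_i$ be a family of subsets of $K_i$. Call a coloring of $U$ \emph{good for $K_i$} if it extends, with the colors $3,4$, to a member of $\mathcal Q_i$. If every one or two cliques have a common good coloring, then all cliques have one.
\end{claim}

\begin{proof}
We use only that $G-X$ is $P_5$-free. Take a counterexample with the fewest vertices. It is connected, it has at least three cliques, and $U$ is bipartite. Call the components of $U$ \emph{blocks}. By minimality, no clique vertex has neighbors on both sides of a block, and no two vertices $z,u\in U$ satisfy $N(z)\subseteq N(u)$. A block is \emph{shared} if it has neighbors in two cliques. The other blocks can be colored to suit their own clique.

A shared block $V$ has a neighbor in every clique $K$. Otherwise a shortest path from $K$ to $V$ has the form $s-u-x-z$, with $u\in U\setminus V$ and $x$ in another clique. Since there is no $P_5$, every neighbor of $z$ outside the clique of $x$ is adjacent to $u$. In particular $V=\{z\}$. As $V$ is shared, we can repeat the argument with $x$ taken from a different clique. This gives $N(z)\subseteq N(u)$, a contradiction.

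At most one block has an edge, since a shortest path between two such blocks would extend at both ends to an induced $P_5$. If there is at most one shared block, the claim is clear, because a block has only two colorings. So assume that there are at least two.

Call a clique \emph{simple} if every shared block has a vertex complete to it. Suppose that a shared block $V$ has no vertex complete to $K$, and let $K'$ be any other clique. Consider a shortest path from $K$ to $K'$ through $V$. Since there is no $P_5$, it has just one inner vertex. That vertex is mixed on $K$ and complete to $K'$.

Suppose that two cliques $K,K'$ are not simple, because of blocks $V,V'$. By the last paragraph $V\ne V'$, so we may assume that $V=\{u\}$. Then $u$ is mixed on $K$ and complete to all other cliques. Some $u'\in V'$ is mixed on $K'$ and complete to $K$. Let $x\in K$ be a non-neighbor of $u$. Let $s,s'\in K'$ be a neighbor and a non-neighbor of $u'$, and let $y$ lie in a third clique. If $y$ is adjacent to $u'$, then $x-u'-y-u-s'$ is an induced $P_5$. Otherwise $y-u-s-u'-x$ is one. So at most one clique is not simple.

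For a simple clique $K_i$, every coloring of the shared blocks is good if $\emptyset\in\mathcal Q_i$. Otherwise the vertices of shared blocks that are complete to $K_i$ must all have one color, so the good colorings form a subset of a pair of opposite colorings. Such subsets are nested if they pairwise intersect. The smallest of them meets the good set of the non-simple clique, if there is one, and we are done.
\end{proof}

Introduce two variables $a_i,b_i$ for each $i$, both ranging over the subsets of $K_i$. Let $R_0$ be the relation saying that $U\cup\bigcup a_i$ is colorable with $3,4$ and $X\cup\bigcup(K_i\setminus b_i)$ with $1,2$. Obtain $R_j$ from $R_{j-1}$ by imposing $a_j=b_j$ and then forgetting these two variables. Then $(G,L)$ is colorable exactly if $R_p$ is non-empty.

Call a relation \emph{Helly} if the following holds whenever each variable is restricted to a set of values: if every one or two of the restrictions can be met together, then all can. By Claim~\ref{cl:side}, applied to both $U$ and $X$, the relation $R_0$ is Helly.

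Suppose that $R_{j-1}$ is Helly, and consider restrictions $\mathcal Q_g$ that are pairwise compatible in $R_j$. Let $A_g$ and $B_g$ be the sets of values of $a_j$ and of $b_j$ that are compatible with $\mathcal Q_g$ in $R_{j-1}$. The sets $A_g$ are nested. Indeed, if $a\in A_g\setminus A_h$ and $a'\in A_h\setminus A_g$, then $\{a,a'\}$, $\mathcal Q_g$ and $\mathcal Q_h$ violate the Helly property. Likewise the sets $B_g$ are nested. Let $A_g$ and $B_h$ be the smallest ones. A tuple of $R_j$ that meets $\mathcal Q_g$ and $\mathcal Q_h$ comes from some value $a_j=b_j=J$ with $J\in A_g\cap B_h$. These two values and all the restrictions are pairwise compatible in $R_{j-1}$. Hence $R_j$ is Helly.

The projections of $R_0$ to pairs of variables can be computed by 2-SAT. By the Helly property, those of $R_j$ can be computed from those of $R_{j-1}$ by trying all $J\subseteq K_j$. This completes the proof of Theorem~\ref{thm:list}.

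\section{The NP-complete cases}\label{sec:hard}

In both reductions we build a list instance and make all complementary vertices adjacent, which does not affect its colorings. We then add a clique $Q=\{q_1,\dots,q_4\}$ and join $q_i$ to the vertices whose lists miss $i$. The resulting graph $G$ is 4-colorable exactly if the list instance is colorable. Let $V_S$ be the set of vertices with list $S$, and let $T$ be the set of wide vertices, which will be stable. Two complementary vertices together dominate $V_S\cup V_{\bar S}\cup Q$, where $S$ is the list of one of them. For an induced path $P$, its \emph{remainder} is $G-N[P]$.

\subsection{Excluding $P_5+P_4$}

Boolean variables are vertices with list $12$. There are two gadgets, each with a list $134$ or $234$ for its vertex $t$.
\begin{itemize}
\item A triangle $t,u,u'$, where $u,u'$ have list $34$ and $t$ is adjacent to a variable $x$. It forces $x=2$ or $x=1$, respectively.
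\item A path $w-u-t-u'-w'$, where $w$ has list $14$, $u,u'$ have list $34$, and $w'$ has list $23$. The vertices $w,t,w'$ are adjacent to variables $x,y,z$, in this order.
\end{itemize}
In the second gadget we can give $u$ and $u'$ the same color unless $x=1$ and $z=2$. So the gadget forbids exactly the triple $(x,y,z)=(1,1,2)$ or $(1,2,2)$, respectively. With constants we can forbid $(1,1)$ and $(2,2)$ on two variables, which gives negation. Hence we can encode 3-SAT.

\begin{claim}\label{cl:A}
The graph $G$ is $(P_5+P_4)$-free.
\end{claim}

\begin{proof}
Write $X,U,W,W'$ for $V_{12},V_{34},V_{14},V_{23}$. The sets $T\cup X\cup W$ and $T\cup X\cup W'$ induce forests of stars. The components of $T\cup U\cup W$ and of $T\cup U\cup W'$ have at most four vertices. The sets $T\cup U$ and $T\cup W\cup W'$ are $P_4$-free. Let $P$ be an induced $P_5$. We show that its remainder is $P_4$-free.

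Suppose that $P$ avoids $Q$. If it meets both $X$ and $U$, its remainder lies in $T\cup W\cup W'$. Otherwise it meets both $W$ and $W'$, and also one of $X,U$. Then its remainder lies in $T\cup X$ or in $T\cup U$.

If $P$ contains $q_1$ or $q_2$, its remainder lies in one of the two forests of stars. Otherwise, by symmetry, $P$ contains $q_3$, and its remainder lies in $T\cup U\cup W'$. A neighbor of $q_3$ on $P$ belongs to $X\cup W\cup\{q_4\}$, so it is complete to $U$ or to $W'$. The remainder therefore lies in $T\cup W'$ or in $T\cup U$.
\end{proof}

\subsection{Excluding $P_6+P_3$ and $P_5+P_3+P_2$}

Take a 3-SAT formula with three literals in each clause. For each variable take two adjacent vertices with list $24$, one for each of its literals. Color $2$ means that the literal is true. For each clause take a vertex $t$ with list $134$, adjacent to the first vertices of three paths, the \emph{legs}. Their lists are
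\[
34,24,12,13,34,24;\qquad 13,34,24,12,13,34,24;\qquad 24,12,13,34,24.
\]
The last vertex of the $i$th leg is the vertex of the $i$th literal, and all other vertices are new.

Call $3,4,2,1$ the \emph{inner} colors of the lists $34,24,12,13$, in this order, and call the other color of each list \emph{outer}. Along a leg, the outer color of a vertex is the inner color of the next one. So a false literal forces inner colors on its whole leg, and three false literals leave no color for $t$.

Conversely, give the legs of true literals their outer colors, and the other legs their inner colors. If the second literal is true, color $1$ is free for $t$. Otherwise, if the first is true, color $3$ is free. Otherwise, if the third is true, color $4$ is free. So $G$ is 4-colorable exactly if the formula is satisfiable.

\begin{claim}\label{cl:B}
The graph $G$ is $(P_5+P_3+P_2)$-free and $(P_6+P_3)$-free.
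\end{claim}

\begin{proof}
Put $\Pi_1=V_{12}\cup V_{34}$ and $\Pi_2=V_{13}\cup V_{24}$. Every leg alternates between these two sets. Apart from edges between complementary vertices, the only edges inside $T\cup\Pi_j$ are the edges at clause vertices and the variable edges. The two neighbors of a clause vertex in $\Pi_2$ are complementary. So every induced $P_3$ in $T\cup\Pi_j$ contains two complementary vertices. It follows that $T\cup\Pi_j$ is $(P_3+P_2)$-free, and that $T\cup V_S$ is $P_3$-free for each list $S$ of size two. Also, $V_{12}\cup V_{24}$ has maximum degree one.

Every induced $P_5$ in $G-Q$ contains two complementary vertices. Indeed, any three consecutive vertices of a leg contain such a pair. A path without such a pair therefore has at most four vertices unless it contains a clause vertex. In that case it would consist of the clause vertex and the first two vertices of two legs. But any two of $\{34,24\}$, $\{13,34\}$, $\{24,12\}$ together contain complementary lists.

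So the remainder of an induced $P_5$ in $G-Q$ lies in some $T\cup\Pi_j$ and is $(P_3+P_2)$-free. An induced $P_6$ in $G-Q$ contains two complementary vertices from one set $\Pi_j$. It also meets the other set, because $T\cup\Pi_j$ is $(P_3+P_2)$-free. So its remainder lies in some $T\cup V_S$ and is $P_3$-free.

Finally, let an induced path contain $q_i$ and a neighbor $a$ of $q_i$. All lists in its remainder contain $i$, and exactly two of the lists $12,13,24,34$ do. If $a\in Q\cup\Pi_1\cup\Pi_2$, then $a$ is complete to the vertices with one of those two lists, so the remainder lies in some $T\cup V_S$. If $a\in T$, then $i=2$ and the remainder lies in $V_{12}\cup V_{24}$. In both cases it is $P_3$-free.
\end{proof}

Claims~\ref{cl:A} and~\ref{cl:B} prove Theorem~\ref{thm:hard}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:mainlist}]
The polynomial cases are given by Theorems~\ref{thm:P6} and~\ref{thm:list}. By \cite{KL,KKTW,Hol,LG,Huang} and Theorem~\ref{thm:hard}, 4-coloring is NP-complete unless $H$ is a disjoint union of paths that contains none of $P_7$, $P_6+P_3$, $P_5+P_4$ and $P_5+P_3+P_2$ as an induced subgraph. Let $H$ be such a graph.

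If a component of $H$ is $P_6$, then all others have at most two vertices, and $H$ is an induced subgraph of some $P_6+rP_2$. In this case list 4-coloring is NP-complete by \cite{GPS}. If a largest component is $P_5$, then either the others have at most two vertices, or one of them is $P_3$ and the rest are single vertices. So $H$ is an induced subgraph of some $P_5+rP_2$, and hence of $P_6+rP_2$, or of some $P_5+P_3+rP_1$. In the remaining case $H$ is an induced subgraph of some $rP_4$.
\end{proof}

\end{document}
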